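\documentclass[10pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\scshape Theorem}[section]
\newtheorem{conjecture}[theorem]{\scshape Conjecture}
\newtheorem{proposition}[theorem]{\scshape Proposition}
\newtheorem{lemma}[theorem]{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\scshape Definition}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}

\title{Anomalous dissipation for the SQG equation}
\author{Claude}
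\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove that the viscous SQG equation exhibits anomalous dissipation of energy. There are a smooth datum and an arbitrarily small force in $L^1_tL^p_x$, both independent of the viscosity, for which the classical solutions dissipate all of their initial energy along a sequence of vanishing viscosities. With forces that depend on the viscosity and converge strongly, we obtain the anomaly in the full limit, also for critical dissipation, and with solutions bounded in $L^3_tC^\beta_x$ for every $\beta<1/3$. The exponent $1/3$ is sharp.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the forced, dissipative surface quasi-geostrophic (SQG) equation
\begin{subequations}\label{eq:SQG}
\begin{align}
&\p_t\theta+u\cdot\nabla\theta+\nu\Lambda^\gamma\theta=f,\qquad \theta|_{t=0}=\theta_0,\\
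&u=u[\theta]:=\nabla^\perp\Lambda^{-1}\theta,\label{eq:law}
\end{align}
\end{subequations}
on $\TT^2=(\RR/2\pi\ZZ)^2$. Here $\Lambda=(-\Delta)^{1/2}$, $\nabla^\perp=(-\p_2,\p_1)$, $1\le\gamma\le2$, and $\theta$ and $f$ have zero mean. Ordinary diffusion corresponds to $\gamma=2$, and critical dissipation to $\gamma=1$. The equation describes the surface temperature of a rotating stratified fluid \cite{HPGS}. Since \cite{CMT} it has also served as a planar model for three-dimensional ideal flow and its turbulence.

\subsection{SQG balance laws and the zeroth law}

Smooth solutions of \eqref{eq:SQG} satisfy the balance of \emph{energy}
\begin{equation}\label{eq:energy}
\frac12\norm{\theta(t)}_{L^2}^2+\nu\int_0^t\|\Lambda^{\gamma/2}\theta\|_{L^2}^2\,ds=\frac12\norm{\theta_0}_{L^2}^2+\int_0^t\!\!\int_{\TT^2}f\theta\,dx\,ds,
\end{equation}
and an analogous balance for the \emph{Hamiltonian} $\norm{\theta}_{\dot H^{-1/2}}^2$. The phenomenology of SQG turbulence \cite{Blumen,HPGS} predicts that the Hamiltonian travels to large scales, while the energy travels to small scales with Kolmogorov's spectrum. This prediction rests on the \emph{zeroth law of turbulence}, or \emph{anomalous dissipation}:
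\begin{equation}\label{eq:zeroth}
\limsup_{\nu\to0}\ \nu\int_0^T\|\Lambda^{\gamma/2}\theta^\nu\|_{L^2}^2\,dt>0 .
\end{equation}
There is numerical evidence for \eqref{eq:zeroth} in \cite{VTB}, and a statistical form of it is a hypothesis in the derivation of flux laws in \cite{LLW}.

Convex integration has given a precise picture for the Hamiltonian. Buckmaster, Shkoller and Vicol \cite{BSV} constructed inviscid weak solutions that do not conserve it. The sharp H\"older threshold was reached in \cite{DGR,LI}, and solutions with $\theta\in C_tL^{4/3+}_x$ were found in \cite{BJN}. These solutions are not inviscid limits of classical solutions with bounded energy. Indeed, the viscous dissipation of the Hamiltonian tends to zero for such solutions, and under much weaker assumptions too \cite{DRLP,DRY}. The anomaly expected on physical grounds is that of the energy. For the energy, the rigorous results known to us are negative. The anomaly is absent above regularity $1/3$ (Proposition~\ref{prop:rigid}), and it is absent from long time averages when a fixed critical damping is added \cite{CTV}. To our knowledge no example of \eqref{eq:zeroth} has been available for SQG.

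\subsection{The SQG equation dissipates anomalously}

Our main result gives such an example, with a datum and a force that do not depend on $\nu$.

\begin{theorem}[Anomalous dissipation with a fixed datum and a fixed force]\label{thm:main}
Let $\gamma=2$. There exist $\theta_0=\cos(\xi\cdot x)$ with $\xi\in\ZZ^2\setminus\{0\}$, a force
\[
f\in C^\infty(\TT^2\times[0,1))\cap L^1(0,1;L^p(\TT^2))\qquad\text{for all }p<\infty,
\]
and a sequence $\nu_j\to0$, such that the unique smooth solutions of \eqref{eq:SQG} on $[0,1)$ satisfy
\begin{equation}\label{eq:total}
\lim_{j\to\infty}\nu_j\int_0^1\norm{\nabla\theta^{\nu_j}}_{L^2}^2\,dt=\frac12\norm{\theta_0}_{L^2}^2,
\qquad
\lim_{j\to\infty}\int_0^1\!\!\int_{\TT^2}f\theta^{\nu_j}\,dx\,dt=0 .
\end{equation}
Given $p_0<\infty$ and $\delta>0$, one may also require $\norm{f}_{L^1_tL^{p_0}_x}\le\delta$.
\end{theorem}

By \eqref{eq:energy}, the solutions have uniformly bounded energy. Viscosity removes all of the initial energy, and in the limit the force does no net work. A force in $L^1_tL^2_x$ cannot cause an anomaly in the heat equation. Nor can it cause an anomaly of enstrophy in the two-dimensional Navier--Stokes equations (Proposition~\ref{prop:rigid}). So Theorem~\ref{thm:main} separates SQG from planar Navier--Stokes flow, although the two have the same dual cascade phenomenology.

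Anomalous dissipation is known for passive scalars, see \cite{DEIJ,AV}. For the forced three-dimensional Navier--Stokes equations it was obtained by Bru\`e and De Lellis \cite{BDL}, and at Onsager-critical regularity in \cite{BCCDS,CP}. Those works use $2\frac12$-dimensional flows, in which the dissipating component is a passive scalar, and their forces depend on $\nu$. The SQG equation has no passive component. The field that is dissipated has order one amplitude, and it drives the fastest motion in the problem.

\subsection{The anomaly occurs up to the Onsager exponent}

If the forces may depend on $\nu$, as in \cite{BDL,BCCDS}, then we can take the full limit and obtain uniform regularity.

\begin{theorem}[Anomalous dissipation at Onsager-critical regularity]\label{thm:onsager}
Let $1\le\gamma\le2$. There exist $\theta_0=\cos(\xi\cdot x)$ with $\xi\in\ZZ^2\setminus\{0\}$, smooth forces $f^\nu$, and smooth solutions $\theta^\nu$ of \eqref{eq:SQG} on $[0,2]$, for $0<\nu\le1$, such that $|\theta^\nu|\le2$ and
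\[
\lim_{\nu\to0}\nu\int_0^2\|\Lambda^{\gamma/2}\theta^\nu\|_{L^2}^2\,dt=\frac12\norm{\theta_0}_{L^2}^2 .
\]
As $\nu\to0$, we have $f^\nu\to f$ in $L^1_tL^p_x$ for all $p<\infty$, and $\theta^\nu\to\theta$ in $L^2_{t,x}$. The limit $\theta$ is a weak solution of the inviscid equation with force $f$. It is smooth for $t<1$, it vanishes for $t>1$, and $\int_0^2\!\int f\theta=0$. The construction can be made to satisfy either one of the following.
\begin{itemize}
\item[\bf(a)] $\theta^\nu\to\theta$ in $L^r(0,2;C^\beta)$ whenever $r\ge1$, $\beta>0$ and $r\beta<1$. In particular this holds in $L^3_tC^\beta_x$ for all $\beta<1/3$.
\item[\bf(b)] $f^\nu\to f$ in $C([0,2];H^s\cap L^p)$ for all $s<1/4$ and $p<\infty$.
\end{itemize}
\end{theorem}

The following statement shows that $1/3$ cannot be improved, and that the SQG constitutive law matters. It follows from the arguments of \cite{CET} and \cite{DL}, which we recall in Appendix~\ref{sec:app}.

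\begin{proposition}[Rigidity]\label{prop:rigid}
Let $f^\nu\to f$ in $L^1(0,T;L^2)$, and let $\theta^\nu$ be smooth solutions of \eqref{eq:SQG} on $[0,T)$ with a common datum. Then the left side of \eqref{eq:zeroth} vanishes in each of the following cases.
\begin{itemize}
\item[\bf(a)] The family $\theta^\nu$ is bounded in $L^3(0,T;B^\beta_{3,\infty})$ for some $\beta>1/3$.
\item[\bf(b)] The law \eqref{eq:law} is replaced by the Biot--Savart law $u=\nabla^\perp\Lambda^{-2}\theta$.
\end{itemize}
\end{proposition}

\subsection{The unforced problem}

Our results have definite limits. The force in Theorem~\ref{thm:main} is not smooth at $t=1$. We control only one sequence of viscosities, and we do not claim the regularity of Theorem~\ref{thm:onsager}(a) for that sequence. The following stronger statement is not proved here.

\begin{conjecture}[Unforced zeroth law]
There is a bounded datum for which \eqref{eq:zeroth} holds with $\gamma=2$ and $f=0$.
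\end{conjecture}

\section{Outline of the proof}

\subsection{The residual}

For a smooth function $\theta$ with zero mean we set
\[
\FF_\nu(\theta)=\p_t\theta+u[\theta]\cdot\nabla\theta+\nu\Lambda^\gamma\theta .
\]
Thus $\theta$ solves \eqref{eq:SQG} with force $\FF_\nu(\theta)$. We use two symmetries. The map $\theta\mapsto-\theta(x_2,x_1,t)$ commutes with $\FF_\nu$. Also, for an integer $\mu\ge1$,
\begin{equation}\label{eq:scaling}
\theta(x,t)=\Theta(\mu x,\mu t)\quad\Longrightarrow\quad
\FF_\nu(\theta)(x,t)=\mu\,\FF_{\nu\mu^{\gamma-1}}(\Theta)(\mu x,\mu t).
\end{equation}
This rescaling preserves the $L^p_x$ norm of the solution and the $L^1_tL^p_x$ norm of the force.

When $\gamma=2$ and $\nu>0$, every smooth datum and smooth force give a unique global smooth solution. This is the standard subcritical theory \cite{CW}, and a smooth force does not affect it. If $\FF_\nu(\theta_*)-\FF_\nu(\theta)=g$, then $e=\theta-\theta_*$ solves
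\[
\p_te+u[\theta]\cdot\nabla e+u[e]\cdot\nabla\theta_*-\nu\Delta e=-g .
\]
Consequently
\begin{equation}\label{eq:stab}
\frac12\frac{d}{dt}\norm{e}_{L^2}^2+\nu\norm{\nabla e}_{L^2}^2\le\norm{\nabla\theta_*}_{L^\infty}\norm{e}_{L^2}^2+\norm{g}_{L^2}\norm{e}_{L^2}.
\end{equation}

\subsection{The main ideas of the proof}

\emph{The cascade.} We first double the frequency of a plane wave of amplitude one, using a very small force. The wave loses half of its Hamiltonian in the process, so something at lower frequency must absorb it. For this we use a shear flow of small amplitude. The wave is much stronger than the shear, and its self-interaction is negligible only while its crests stay straight and evenly spaced. We therefore take a sawtooth shear, which is linear outside thin strips, and let the force erase the wave inside the strips. Once neighboring pieces have slipped by a whole number of wavelengths, they fit together into a new plane wave, and the force fills in the strips. The costs of successive octaves are summable, and so are their durations. This proves Theorem~\ref{thm:onsager}. Alternating piecewise linear shears were used for passive scalars in \cite{DEIJ}. Stretching a high frequency layer by a lower one is the basic step in the forced blow-up constructions of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}.

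\emph{One force for a sequence of viscosities.} Each octave lasts for many turnover times of the wave. Hence \eqref{eq:stab} loses control of the viscous solution long before the cascade reaches the dissipative scale. We need a correction of the force that steers the solution with viscosity $\nu_j$, yet leaves the inviscid solution on course, because all smaller viscosities must still follow it.

We add to the inviscid solution short pulses $W$ whose frequency lies beyond the dissipative scale of $\nu_j$, and we define the force to be the new residual. The inviscid solution contains the pulse, and the force exactly cancels the Reynolds stress of the pulse. In the viscous solution the pulse is damped and hardly appears. That solution feels the cancelling force alone. We can prescribe this force, and we use it to erase the current deviation.

The Reynolds stress is computed through the high-high-low interaction found in \cite{BSV}, with transported, frequency localized waves as in \cite{IV,BSV}. The use of only two directions follows \cite{CKL,IM}. Producing controls through the nonlinearity is familiar from \cite{AS}, and alternating control with free dissipation from \cite{LR}. The new point is that a stress can be made to act on one of two solutions that share the same force.

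\subsection{Notation}

We write $\{a,b\}=\nabla^\perp a\cdot\nabla b$, so that $u[\theta]\cdot\nabla\theta=\{\Lambda^{-1}\theta,\theta\}$. Fourier coefficients are normalized by $\theta=\sum_\eta\hat\theta(\eta)e^{i\eta\cdot x}$. Periodic functions are identified with their extensions to $\RR^2$, and convolutions are taken on $\RR^2$. All states and forces are real and have zero mean. We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on Sobolev exponents and on numbers of derivatives, but not on the parameters of the construction.

\section{The cascade scheme}

\subsection{Parameters}

The cascade passes through the wave vectors
\[
\xi_q=(2^q,2^{q-1})\quad\text{for $q$ even},\qquad \xi_q=(2^{q-1},2^q)\quad\text{for $q$ odd},
\]
starting from a large index $q_0$. We set $\theta_0=\cos(\xi_{q_0}\cdot x)$. We factor $2^q=\mu_qk_q$ into powers of two, where $\mu_q$ is the frequency of the $q$th shear. Its amplitude is $B_q$, and it acts for the time $\tau_q=(B_q\mu_q)^{-1}$. We use two choices:
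\begin{align}
&k_q=2^{\lfloor\sqrt q\rfloor},\qquad B_q=q^{-2};\label{eq:fast}\\
&q^8\le\mu_q<2q^8,\qquad B_q=\mu_q^{-3/4}.\label{eq:slow}
\end{align}
In both cases $k_q\to\infty$, $B_q\log k_q\to0$, $2^q\tau_q\to\infty$ and $\sum\tau_q<\infty$.

\subsection{The inductive step}

The first proposition advances the wave by one octave.

\begin{proposition}[One stage]\label{prop:stage}
Let $k\ge4$ be a power of two, let $0<B\le1/\log k$, $0\le\nu\le Bk^{-\gamma}$ and $|m_0|\le1$. There is a smooth function $\Theta$ on $\TT^2\times[0,1/B]$, depending continuously in $C^\infty$ on $(\nu,m_0)$, with the following properties.
\begin{itemize}
\item[\bf(a)] We have $\Theta=m(t)\cos(kx_1+\frac k2x_2)$ for $Bt\le\frac1{10}$ and $\Theta=m(t)\cos(kx_1+2kx_2)$ for $Bt\ge\frac9{10}$. At these times $\FF_\nu(\Theta)=0$. Here $m(0)=m_0$ and $|m|\le|m_0|$, and $m\equiv m_0$ if $\nu=0$.
\item[\bf(b)] We have $\norm{\Theta}_{L^\infty}\le1+CB\log k$, and $\|\p_t^j\nabla^i\Theta\|_{L^\infty}\lesssim k^{i+j}$ for all $i,j\ge0$.
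\item[\bf(c)] For $2\le p<\infty$ and $0\le s<1/2$, at every time,
\[
\norm{\FF_\nu(\Theta)}_{L^p}\lesssim k^{-\frac1{2p}}+B^2\log k,\qquad
\norm{\FF_\nu(\Theta)}_{H^s}\lesssim k^{s-\frac14}+B^2 .
\]
\end{itemize}
\end{proposition}

We apply the proposition with $k=k_q$ and $B=B_q$, and we rescale by \eqref{eq:scaling} with $\mu=\mu_q$. For odd $q$ we also reverse the sign of $m_0$ and apply the reflection. We call the result \emph{stage $q$}. It lasts for the time $\tau_q$, it turns a multiple of $\cos(\xi_q\cdot x)$ into a multiple of $\cos(\xi_{q+1}\cdot x)$, and it is available whenever $\nu2^{\gamma q}\tau_q\le1$. Its force $f_q$ satisfies
\begin{align}
\norm{f_q}_{L^1_tL^p_x}&\lesssim B_q^{-1}k_q^{-\frac1{2p}}+B_q\log k_q,\label{eq:cost1}\\
\norm{f_q}_{L^\infty_t(H^s\cap L^p)}&\lesssim\mu_q^{1+s}\big(k_q^{s-\frac14}+B_q^2\big)+\mu_q\big(k_q^{-\frac1{2p}}+B_q^2\log k_q\big).\label{eq:cost2}
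\end{align}
The right side of \eqref{eq:cost1} is summable for both choices of parameters. For the choice \eqref{eq:slow} and $s<1/4$, the right side of \eqref{eq:cost2} tends to zero.

The second proposition makes a viscous solution and an inviscid solution, driven by the same force, arrive at almost the same state.

\begin{definition}
A smooth function $\vartheta$ is \emph{$N$-regular} on a time interval if, at each time in it, $\hat\vartheta(\eta)=0$ for $|\eta|>N$ and $\sum_\eta(|\hat\vartheta(\eta)|+|\p_t\hat\vartheta(\eta)|)\le N$. The \emph{cost} of a perturbation $W$ of $\vartheta$ is $\norm{\FF_0(\vartheta+W)-\FF_0(\vartheta)}_{L^1_tL^\infty_x}$.
\end{definition}

\begin{proposition}[Main Proposition]\label{prop:steer}
Let $\gamma=2$. There are absolute constants $\kappa,\nu_*\in(0,1)$ with the following property. Let $0<\nu\le\nu_*$ and $N=\nu^{-\kappa}$. Let $\vartheta$ be $N$-regular on $[0,S]$, where $N^{-1}\le S\le N$, and suppose that $\vartheta=\cos(\xi\cdot x)$ on $[S-N^{-1},S]$. Let $\theta_{\rm in}$ be smooth, with $\norm{\theta_{\rm in}-\vartheta(0)}_{L^2}\le N\nu$.

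Then for every $\eta>0$ there is $W\in C_c^\infty(\TT^2\times(0,S))$, of cost at most $\nu^{1/100}$, such that the solution of
\[
\FF_\nu(\theta)=\FF_0(\vartheta+W),\qquad\theta(0)=\theta_{\rm in},
\]
satisfies $\norm{\theta(S)-\vartheta(S)}_{L^2}\le\eta$.
\end{proposition}

Proposition~\ref{prop:stage} is proved in Section~\ref{sec:stage}, and Proposition~\ref{prop:steer} in Sections~\ref{sec:control} and~\ref{sec:iterate}. We first deduce the theorems.

\subsection{Proof of Theorem~\ref{thm:onsager}}

Use \eqref{eq:fast} for (a) and \eqref{eq:slow} for (b). Put $t_q=1-\sum_{q'\ge q}\tau_{q'}$, and take $q_0$ so large that $t_{q_0}>0$ and all stages are bounded by $2$. For $\nu>0$, let $q_\nu$ be the least $q\ge q_0$ with $\nu2^{\gamma q}\tau_q>1$. It is finite, and it tends to infinity as $\nu\to0$.

On $[0,t_{q_0}]$ let $\theta^\nu$ be the freely decaying plane wave with datum $\theta_0$. On $[t_q,t_{q+1}]$, for $q_0\le q<q_\nu$, use stage $q$ with the amplitude inherited at time $t_q$. After $t_{q_\nu}$ let the plane wave decay freely. By Proposition~\ref{prop:stage}(a), $\theta^\nu$ and $f^\nu=\FF_\nu(\theta^\nu)$ are smooth. Moreover
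\begin{equation}\label{eq:decay}
|\theta^\nu(x,t)|\le e^{-(t-t_{q_\nu})/\tau_{q_\nu}}\qquad\text{for }t\ge t_{q_\nu}.
\end{equation}
Define $\theta$ and $f$ on $[0,1)$ in the same way, using $\nu=0$ and all the stages. Extend them by zero for $t\ge1$.

On each interval $[0,t_q]$ we have $(\theta^\nu,f^\nu)\to(\theta,f)$ in $C^\infty$. On $[t_q,2]$ the bounds \eqref{eq:cost1} and \eqref{eq:cost2} show that the forces are small for large $q$, uniformly in $\nu$. This gives the convergence of the forces, including (b). By \eqref{eq:decay} and bounded convergence, $\theta^\nu\to\theta$ in $L^2_{t,x}$. Hence $\theta$ is a weak solution.

For (a), note that $\norm{\theta^\nu}_{C^\beta}\lesssim2^{q\beta}$ during stage $q$. Together with \eqref{eq:decay}, this gives, once $q_\nu\ge q$,
\[
\int_{t_q}^2\norm{\theta^\nu}_{C^\beta}^r\,dt\lesssim\sum_{q'\ge q}2^{q'r\beta}\tau_{q'} .
\]
The same bound holds for $\theta$. For the choice \eqref{eq:fast} the series converges when $r\beta<1$, and (a) follows.

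Finally, $\norm{\theta(t_q)}_{L^2}=\norm{\theta_0}_{L^2}$ for every $q$, so \eqref{eq:energy} with $\nu=0$ gives $\int_0^2\!\int f\theta=0$. The work of $f^\nu$ therefore tends to zero. Since $\theta^\nu(2)\to0$ uniformly, \eqref{eq:energy} gives the limit of the dissipation. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We use \eqref{eq:fast} and the inviscid stages of amplitude one.

\emph{Truncation.} We first make the stages regular. Before rescaling, discard the Fourier modes of $\Theta$ with $|\eta|>k^{10}$. By Proposition~\ref{prop:stage}(b), $|\p_t^j\hat\Theta(\eta)|\lesssim k^{4+j}|\eta|^{-4}$ for $j=0,1$. Hence
\[
\sum_\eta|\eta||\hat\Theta|\lesssim k^4,\qquad\sum_{|\eta|>k^{10}}\big(|\eta||\hat\Theta|+|\p_t\hat\Theta|\big)\lesssim k^{-5}.
\]
So the truncation changes $\FF_0(\Theta)$ by $O(k^{-1})$ in $L^\infty$. It preserves \eqref{eq:cost1} and the plane waves at both ends. The truncated function is $Ck^{10}$-regular. We use these truncated stages from now on.

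\emph{The induction.} Fix a small $\delta_0>0$ and put $\delta_j=2^{-j}\delta_0$. Take $q_0$ large, and set
\[
s_0=1-\sum_{q\ge q_0}\tau_q-2\sum_{j\ge1}\delta_j>0 .
\]
We construct a smooth function $\vartheta$ on $[0,1)$, and the force will be $f=\FF_0(\vartheta)$. On $[0,s_0]$ set $\vartheta=\theta_0$.

Suppose that $\vartheta$ has been defined on $[0,s_{j-1}]$, and that it equals $\cos(\xi_{q_{j-1}}\cdot x)$ near $s_{j-1}$. Let $\nu=\nu_j\le1/j$ be very small, depending on all previous choices. Define $q_j>q_{j-1}$ by
\[
2^{q_j}\le\nu^{-2/3}<2^{q_j+1}.
\]
Extend $\vartheta$ provisionally by a pause of length $\delta_j$, then by the stages $q_{j-1},\dots,q_j-1$, and then by a second pause of length $\delta_j$. During a pause $\vartheta$ is constant in time. Call the final time $s_j$. We shall perturb this extension, at a total cost of at most $\delta_j$, so that
\begin{equation}\label{eq:goal}
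\norm{\theta^{\nu_j}(s_j)}_{L^2}\le 1/j .
\end{equation}
The perturbations will be supported in the interiors of the first pause and of the stages. We choose them in reverse order of time.

During the second pause the force is zero. There the viscous solution starting from $\cos(\xi_{q_j}\cdot x)$ decays by a factor at most $\exp(-\nu^{-1/3}\delta_j/4)$. So for small $\nu$, by \eqref{eq:stab}, there is $\eta_{q_j}>0$ such that \eqref{eq:goal} holds whenever the viscous solution enters this pause within $\eta_{q_j}$ of that wave in $L^2$.

Suppose that $q_{j-1}\le q<q_j$ and that $\eta_{q+1}$ has been chosen. Undo the rescaling of stage $q$. The viscosity becomes $\nu\mu_q\le\nu^{1/3}$, so the corresponding $N$ in Proposition~\ref{prop:steer} is at least $\nu^{-\kappa/3}$. The unscaled stage has duration $q^2\le q_j^2$, and it is $C2^{10\sqrt{q_j}}$-regular. Since $q_j\lesssim\log(1/\nu)$, the proposition applies for small $\nu$, uniformly in $q$. We use it with $\theta_{\rm in}$ equal to the initial plane wave, and we rescale back.

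This gives a perturbation of stage $q$, of cost at most $\nu^{1/300}$, which carries the viscous solution from $\cos(\xi_q\cdot x)$ to within $\eta_{q+1}/2$ of $\cos(\xi_{q+1}\cdot x)$. Fix this perturbation. By \eqref{eq:stab} there is $\eta_q>0$ such that every smooth state within $\eta_q$ of $\cos(\xi_q\cdot x)$ is carried to within $\eta_{q+1}$ of $\cos(\xi_{q+1}\cdot x)$.

After finitely many steps we have $\eta_{q_{j-1}}$. The function $\vartheta$ on $[0,s_{j-1}]$ was fixed before $\nu$. So \eqref{eq:stab}, with $\theta_*=\vartheta$ and $g=-\nu\Delta\vartheta$, gives
\begin{equation}\label{eq:inviscid}
\sup_{t\le s_{j-1}}\norm{\theta^\nu(t)-\vartheta(t)}_{L^2}\le C_j\nu
\end{equation}
for all $\nu$, with $C_j$ independent of $\nu$. For small $\nu$ the right side is at most $\nu^{1-\kappa}$. We may thus apply Proposition~\ref{prop:steer} to the first pause, with $\theta_{\rm in}=\theta^\nu(s_{j-1})$ and $\eta=\eta_{q_{j-1}}$. This yields \eqref{eq:goal}. The total cost is at most $\nu^{1/100}+q_j\nu^{1/300}$, which is less than $\delta_j$ for small $\nu$. The induction is complete.

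\emph{Conclusion.} We have $s_j\to1$, and $f$ is smooth on $[0,1)$. By \eqref{eq:cost1},
\[
\norm{f}_{L^1_tL^p_x}\lesssim\delta_0+\sum_{q\ge q_0}\big(q^2k_q^{-\frac1{2p}}+q^{-3/2}\big).
\]
This is finite for all $p<\infty$. For $p=p_0$ it is at most $\delta$ if $\delta_0$ is small and $q_0$ is large.

By \eqref{eq:energy}, the $\theta^{\nu_j}$ are uniformly bounded in $L^\infty_tL^2_x$. By \eqref{eq:inviscid} they converge to $\vartheta$ in $L^2$ at each time $t<1$. Since $\norm{\vartheta(s_j)}_{L^2}=\norm{\theta_0}_{L^2}$ for all $j$, dominated convergence gives
\[
\int_0^1\!\!\int f\theta^{\nu_j}\longrightarrow\int_0^1\!\!\int f\vartheta=0 .
\]
By \eqref{eq:goal}, for $s_j\le t<1$ we have $\norm{\theta^{\nu_j}(t)}_{L^2}\le1/j+\int_{s_j}^1\norm{f}_{L^2}\,dt$, and this tends to zero. Letting $t\to1$ and then $j\to\infty$ in \eqref{eq:energy} proves \eqref{eq:total}. \qed

\section{The cascade stage}\label{sec:stage}

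In this section we prove Proposition~\ref{prop:stage}. Put $n=\sqrt k\ge2$.

\subsection{Technical preliminaries}

\subsubsection{Modulated plane waves}

\begin{lemma}\label{lem:mod}
Let $\xi=(k,\xi_2)$ with $|\xi_2|\le2k$, and let $-1\le r\le2$. Let $A=A(x_2)$ be smooth, and suppose that $Ae^{i\xi\cdot x}$ is periodic. Then $\Lambda^r(Ae^{i\xi\cdot x})=(|\xi|^rA+A_r)e^{i\xi\cdot x}$, where $A_r=A_r(x_2)$ satisfies
\[
\|A_r^{(j)}\|_{L^p}\lesssim k^{r-1}\|A^{(j+1)}\|_{L^p}+k^{r-3}\|A^{(j+3)}\|_{L^p}
\]
for $j\ge0$ and $1\le p\le\infty$. The norms are taken over one period.
\end{lemma}

\begin{proof}
Let $h(\eta)=(1+(\xi_2/k+\eta)^2)^{r/2}$. Then $A_r$ is obtained from $A$ by the multiplier $k^r(h(\eta/k)-h(0))$. Write $h(\eta)-h(0)=(\eta+\eta^3)G(\eta)$. The function $G$ is smooth, and $|G|+|G'|\lesssim(1+|\eta|)^{-1}$. So $G\in H^1(\RR)$, and $G$ is the Fourier transform of an integrable kernel. Each $|A^{(j)}|$ is $2\pi$-periodic, so the estimate follows from Minkowski's inequality.
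\end{proof}

\subsubsection{The sawtooth and the cutoffs}

Take the $2\pi$-periodic function equal to $y-\pi$ on $(0,2\pi)$. Let $V$ be its convolution with a standard even mollifier supported in $[-1/n,1/n]$. Then $V$ has zero mean, and for every $l\ge0$,
\begin{equation}\label{eq:V}
|\hat V(j)|\lesssim|j|^{-1}(1+|j|/n)^{-l}.
\end{equation}
Let $\chi(y)\in[0,1]$ be smooth and periodic, with $|\chi^{(j)}|\lesssim n^j$. We take $\chi=0$ within distance $2/n$ of $2\pi\ZZ$, and $\chi=1$ at distance at least $3/n$. Near the support of $\chi$, the function $V(y)-y$ is locally constant, with values in $\pi\ZZ$.

Let $\zeta,\rho\in[0,1]$ be fixed smooth functions of $Bt$. We take $\zeta=0$ for $Bt\notin[\frac1{10},\frac9{10}]$ and $\zeta=1$ for $Bt\in[\frac14,\frac34]$. We take $\rho=0$ for $Bt\le\frac13$ and $\rho=1$ for $Bt\ge\frac23$.

\subsection{Construction of the stage}

Define
\[
\xi(t)=\big(k,\tfrac k2+\tfrac{3k}2\rho\big),\qquad
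A=1-\zeta+\zeta\chi(x_2)\,e^{\frac{3ik}2\rho\,(V(x_2)-x_2)},\qquad
m(t)=m_0\,e^{-\nu\int_0^t|\xi|^\gamma}.
\]
The wave is $\theta_w=m\Re(Ae^{i\xi\cdot x})$. Since $3k/2$ is even, the exponential in $A$ equals one on the support of $\chi$ when $\rho\in\{0,1\}$. When $\zeta=1$ we have
\[
Ae^{i\xi\cdot x}=\chi\, e^{i(kx_1+\frac k2x_2+\frac{3k}2\rho V)} .
\]
So $Ae^{i\xi\cdot x}$ is periodic at all times, and $\theta_w$ is smooth with zero mean. Also $|A|\le1$. The derivatives of $A$ in $x_2$ are supported where $\chi'\ne0$, so
\begin{equation}\label{eq:A}
\|A^{(j)}\|_{L^p}\lesssim n^{j-1/p}\quad(j\ge1),\qquad
\|A_r^{(j)}\|_{L^p}\lesssim k^{r-1}n^{j+1-1/p}\quad(j\ge0),
\end{equation}
where the second bound comes from Lemma~\ref{lem:mod}.

The shear $\theta_s(x_2,t)$ is the function with zero mean defined by
\[
U_0=-\tfrac32\rho'V,\qquad U=U_0+|\xi|^{-1}\Lambda U_0,\qquad\p_2\theta_s=-\Lambda U .
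\]
Then $u[\theta_s]=(U,0)$. By \eqref{eq:V}, for all $i,l\ge0$,
\begin{equation}\label{eq:shear}
|\p_t^i\hat\theta_s(j)|=|\p_t^i\hat U(j)|\lesssim B^{1+i}|j|^{-1}(1+|j|/n)^{-l}.
\end{equation}

We set $\Theta=\theta_w+\theta_s$. Property (a) and the continuous dependence are immediate. Each derivative of $\theta_w$ in space or time costs at most a factor $Ck$, and \eqref{eq:shear} gives $\norm{\theta_s}_{L^\infty}\lesssim B\log k$ as well as the bounds on the derivatives of $\theta_s$. This proves (b).

\subsection{The force}

The profile $U_0$ was chosen so that
\[
(\p_t+U_0\p_1)\theta_w=m\zeta'(\chi-1)\cos(\xi\cdot x)-\nu|\xi|^\gamma\theta_w .
\]
Write $\Lambda^{-1}\theta_w=|\xi|^{-1}\theta_w+\psi$, where $\psi=m\Re(A_{-1}e^{i\xi\cdot x})$. The interaction of the wave with the shear is
\[
u[\theta_s]\cdot\nabla\theta_w+u[\theta_w]\cdot\nabla\theta_s
=\big(U-|\xi|^{-1}\Lambda U\big)\p_1\theta_w-\Lambda U\,\p_1\psi .
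\]
Now $U-|\xi|^{-1}\Lambda U=U_0+|\xi|^{-2}\p_2^2U_0$. Moreover $\p_2^2U_0$ vanishes on the support of $\theta_w$, because $\zeta=1$ when $\rho'\neq0$, and $V''=0$ on the support of $\chi$. The shear does not interact with itself. Therefore
\begin{align*}
\FF_\nu(\Theta)&=m\zeta'(\chi-1)\cos(\xi\cdot x)+\{\psi,\theta_w\}-\Lambda U\,\p_1\psi+\nu m\Re(A_\gamma e^{i\xi\cdot x})+(\p_t+\nu\Lambda^\gamma)\theta_s\\
&=:f_{\rm cut}+f_{\rm self}+f_{\rm cross}+f_{\rm diss}+f_{\rm shear}.
\end{align*}

\emph{Cutting error.} Since $\chi-1$ is supported on a set of measure $O(1/n)$, we have $\norm{f_{\rm cut}}_{L^p}\lesssim Bn^{-1/p}$.

\emph{Self-interaction error.} The terms in which both derivatives fall on the common phase cancel. Explicitly,
\[
f_{\rm self}=m\,\p_1\psi\,\Re(A'e^{i\xi\cdot x})-m\Re(A_{-1}'e^{i\xi\cdot x})\,\p_1\theta_w .
\]
By \eqref{eq:A}, $\norm{f_{\rm self}}_{L^p}\lesssim k^{-1}n^{2-1/p}=n^{-1/p}$.

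\emph{Cross error.} By \eqref{eq:shear}, $\norm{\Lambda U}_{L^\infty}\lesssim Bn$. By \eqref{eq:A}, $\norm{\p_1\psi}_{L^p}\lesssim n^{-1-1/p}$. Hence $\norm{f_{\rm cross}}_{L^p}\lesssim Bn^{-1/p}$.

\emph{Dissipation error.} By \eqref{eq:A}, $\norm{f_{\rm diss}}_{L^p}\lesssim\nu k^{\gamma-1}n^{1-1/p}\le Bn^{-1/p}$.

In each of these four estimates, one more spatial derivative costs at most a factor $Ck$. So the sum of the four errors is $O(k^{-1/(2p)})$ in $L^p$ and, by interpolation, $O(k^{s-1/4})$ in $H^s$.

\emph{Shear error.} We have $\nu|j|^\gamma\le B(1+|j|/n)^2$. Thus \eqref{eq:shear} gives $|\hat f_{\rm shear}(j)|\lesssim B^2|j|^{-1}(1+|j|/n)^{-1}$. It follows that $\norm{f_{\rm shear}}_{L^\infty}\lesssim B^2\log k$, and that $\norm{f_{\rm shear}}_{H^s}\lesssim B^2$ for $s<1/2$. This proves (c) and completes the proof of Proposition~\ref{prop:stage}. \qed

\section{The control perturbation}\label{sec:control}

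In Sections~\ref{sec:control} and~\ref{sec:iterate} we take $\gamma=2$. The following lemma improves the deviation of the viscous solution by a small power, in a short time and at a small cost.

\begin{lemma}[One control step]\label{lem:step}
There is an absolute constant $M\ge10$ such that the following holds for all sufficiently small $\sigma>0$ and all $0<\eps\le\eps_0(\sigma)$. Put $N=\eps^{-\sigma}$, $T=N^{-M}$ and $I=[t_0,t_0+2T]$. Let $\eps/N\le\nu\le1$. Let $\vartheta$ and $\theta_*$ be $N$-regular on $I$, and suppose that $r=\theta_*-\vartheta$ and $g=\FF_\nu(\theta_*)-\FF_0(\vartheta)$ satisfy
\[
\norm{u[r]}_{L^\infty_{t,x}}\le\nu,\qquad\norm{g}_{L^1_tL^2_x}\le\eps N^{-2}.
\]
Let $\theta_{\rm in}$ be smooth, with $\norm{\theta_{\rm in}-\theta_*(t_0)}_{L^2}\le\eps$.

Then there is a smooth perturbation $W$ of $\vartheta$, supported in the interior of $I$ and of cost at most $\eps^{1/30}$, such that the solution of $\FF_\nu(\theta)=\FF_0(\vartheta+W)$ with $\theta(t_0)=\theta_{\rm in}$ satisfies
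\[
\norm{(\theta-\theta_*)(t_0+2T)}_{L^2}\le\eps/N .
\]
\end{lemma}

The proof occupies the rest of this section. We choose first $M$ large, then $\sigma$ small, and finally $\eps_0$ small, so that $N$ is large. The letter $C$ denotes absolute constants, independent of $M$ and $\sigma$. We write $a\preceq b$ if $a\le N^{C(M)}b$, with an exponent that depends only on $M$. Such factors are smaller than any given negative power of $\eps$ once $\sigma$ is small. We put
\[
\tau=N^{-2M},\qquad\lambda=\lceil\eps^{-9/10}\rceil,\qquad L=(\nu T)^{-1/2}.
\]
These are the duration of the pulses, their frequency, and the effective frequency of the deviation. We have $1\le L\preceq\eps^{-1/2}$ and $N\le\lambda/8$.

\subsection{Technical preliminaries}

\subsubsection{The starting time}

Let $e=\theta-\theta_*$. We have $\norm{\nabla\theta_*}_{L^\infty}\le N^2$ and $TN^2\ll1$. So, as long as $W=0$, estimate \eqref{eq:stab} gives $\norm{e}_{L^2}\le2\eps$ and $\nu\int\norm{\nabla e}_{L^2}^2\,dt\lesssim\eps^2$. Hence there is $t_1\in(t_0,t_0+T)$ at which the unperturbed solution satisfies
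\begin{equation}\label{eq:e1}
\norm{e(t_1)}_{L^2}\le2\eps,\qquad\norm{\nabla e(t_1)}_{L^2}\lesssim\eps L .
\end{equation}
We shall take $W$ supported in the interior of $J=[t_1,t_1+\tau]$.

\subsubsection{Decomposition of the deviation}

For $\omega\in\Omega=\{(1,0),(1,1)\}$, let $\PP_\omega=|\omega|^{-2}(\omega^\perp\cdot\nabla)(\omega\cdot\nabla)$. These two operators are $\p_1\p_2$ and $\frac12(\p_2^2-\p_1^2)$, so $4\sum_\omega\PP_\omega^2=\Delta^2$. Therefore
\[
e(t_1)=\sum_{\omega\in\Omega}\PP_\omega R_\omega,\qquad R_\omega=4\PP_\omega\Delta^{-2}e(t_1).
\]
By \eqref{eq:e1}, $\norm{R_\omega}_{H^2}\lesssim\eps$ and $\norm{R_\omega}_{H^3}\lesssim\eps L$. In particular $|R_\omega|\le C_1\eps/2$ for an absolute constant $C_1$. Define
\[
a_\omega=\big(|\omega|\lambda\,(C_1\eps+R_\omega)\big)^{1/2}.
\]
The Moser composition estimate gives the first two of the following bounds. The third follows by interpolation and the embedding $H^{2+1/50}\subset C^1$:
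\begin{equation}\label{eq:a}
\norm{a_\omega}_{H^2}\lesssim(\lambda\eps)^{1/2},\qquad
\norm{a_\omega}_{H^3}\lesssim(\lambda\eps)^{1/2}L,\qquad
\norm{a_\omega}_{C^1}\lesssim(\lambda\eps)^{1/2}L^{1/50}\preceq\eps^{1/25}.
\end{equation}

\subsubsection{Convolutions in Lagrangian coordinates}

Let $D_t=\p_t+u[\vartheta]\cdot\nabla$. Let $X(\alpha,t)$ be the flow of $u[\vartheta]$ with $X(\alpha,t_1)=\alpha$, and let $\Phi=X^{-1}$. Since $\vartheta$ is $N$-regular and $M$ is large, on $J$ we have
\begin{equation}\label{eq:flow}
\norm{X-\mathrm{id}}_{C^3}+\norm{\Phi-\mathrm{id}}_{C^3}\le\tau N^C\le\tfrac12,\qquad
\norm{\p_tX}_{C^3}+\norm{\p_t^2X}_{C^3}\le N^C .
\end{equation}
Composition with $X$ preserves measure and Poisson brackets, and it turns $D_t$ into $\p_t$.

Put $Y=Y(\alpha,t,y)=\lambda\big(X(\alpha,t)-X(\alpha-y/\lambda,t)\big)=\int_0^1DX(\alpha-sy/\lambda,t)\,y\,ds$. For $i,j\le2$,
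\begin{equation}\label{eq:Y}
|Y|\ge\tfrac12|y|,\qquad|\nabla_\alpha^i(Y-y)|\le\tau N^C|y|,\qquad|\p_t^j\nabla_\alpha^iY|\le N^C|y| .
\end{equation}

\begin{lemma}\label{lem:conv}
Let $K$ be a Schwartz function, let $K_\lambda=\lambda^2K(\lambda\,\cdot)$, and let $\omega\in\ZZ^2$. Suppose that $h\circ X=c\,e^{i\lambda\omega\cdot\alpha}$ on $J$. Then $(K_\lambda*h)\circ X=c^K e^{i\lambda\omega\cdot\alpha}$, where
\begin{equation}\label{eq:conv}
c^K(\alpha,t)=\int_{\RR^2}K(Y)\,e^{-i\omega\cdot y}\,c(\alpha-y/\lambda,t)\,dy .
\end{equation}
Moreover $\|\p_t^jc^K\|_{C^i}\le C_KN^C\max_{j'\le j}\|\p_t^{j'}c\|_{C^i}$ for $i\le1$ and $j\le2$.
\end{lemma}

\begin{proof}
In $\int K_\lambda(X(\alpha,t)-x')h(x')\,dx'$ substitute $x'=X(\alpha-y/\lambda,t)$. This gives \eqref{eq:conv}. By \eqref{eq:Y}, the relevant derivatives of $K(Y)$ are bounded by $C_KN^C(1+|y|)^{-3}$, so we may differentiate under the integral.
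\end{proof}

\subsection{Construction of the perturbation}

Choose two real functions $\zeta_\omega(t)$ with disjoint supports in the interior of $J$, such that $\int\zeta_\omega^2\,dt=1$ and $|\p_t^j\zeta_\omega|\lesssim\tau^{-j-1/2}$. Fix a real $\varphi\in C_c^\infty(\{|\xi|<1/8\})$ with $\varphi(0)=1$. Let $P_\omega$ be the Fourier multiplier with symbol $\varphi(\xi/\lambda-\omega)$. Define
\[
Z_\omega=P_\omega\big(\zeta_\omega\,a_\omega(\Phi)\,e^{i\lambda\omega\cdot\Phi}\big),\qquad
\Psi_\omega=\Lambda^{-1}Z_\omega,\qquad
W=\sum_{\omega\in\Omega}\big(Z_\omega+\overline{Z_\omega}\big).
\]
The two pulses are never present at the same time. Hence $\FF_0(\vartheta+W)-\FF_0(\vartheta)=F_{\rm high}+F_{\rm low}$, where
\begin{align*}
F_{\rm high}&=\sum_\omega2\Re\big(D_tZ_\omega+\{\Psi_\omega,\vartheta\}+\{\Psi_\omega,Z_\omega\}\big),\\
F_{\rm low}&=\sum_\omega\big(\{\Psi_\omega,\overline{Z_\omega}\}+\{\overline{\Psi_\omega},Z_\omega\}\big).
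\end{align*}
The frequencies of $F_{\rm high}$ lie in $\{\lambda/2\le|\xi|\le4\lambda\}$, and those of $F_{\rm low}$ lie in $\{|\xi|\le\lambda/4\}$.

\subsection{The high frequency force}

Fix $\omega$ and drop the subscript. Both $P$ and $\lambda\Lambda^{-1}P$ are convolutions of the form in Lemma~\ref{lem:conv}. Thus
\[
Z\circ X=b\,e^{i\lambda\omega\cdot\alpha},\qquad\Psi\circ X=\lambda^{-1}\tilde b\,e^{i\lambda\omega\cdot\alpha},
\]
and by \eqref{eq:a} we have $\|\p_t^jb\|_{C^1}+\|\p_t^j\tilde b\|_{C^1}\preceq\eps^{1/25}$ for $j\le2$. The three terms of $F_{\rm high}$ become
\begin{align*}
(D_tZ)\circ X&=e^{i\lambda\omega\cdot\alpha}\,\p_tb,\\
\{\Psi,\vartheta\}\circ X&=e^{i\lambda\omega\cdot\alpha}\big(i\tilde b\,\omega^\perp\!\cdot\nabla(\vartheta\circ X)+\lambda^{-1}\{\tilde b,\vartheta\circ X\}\big),\\
\{\Psi,Z\}\circ X&=e^{2i\lambda\omega\cdot\alpha}\big(i\tilde b\,\omega^\perp\!\cdot\nabla b-ib\,\omega^\perp\!\cdot\nabla\tilde b+\lambda^{-1}\{\tilde b,b\}\big).
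\end{align*}
No positive power of $\lambda$ appears. We conclude that
\begin{equation}\label{eq:high}
\norm{F_{\rm high}}_{L^\infty}+\norm{D_tF_{\rm high}}_{L^\infty}\preceq\eps^{1/25}.
\end{equation}

The response of the viscous solution to this force is, to leading order,
\[
w=(-\nu\Delta)^{-1}F_{\rm high}.
\]
On the frequency support of $F_{\rm high}$, the operators $\lambda^2\Delta^{-1}$ and $\lambda^2\nabla^\perp\Lambda^{-1}\Delta^{-1}$ are again convolutions of the form in Lemma~\ref{lem:conv}. We apply that lemma with $\omega=0$ and obtain
\begin{equation}\label{eq:w}
\norm{w}_{L^\infty}+\norm{u[w]}_{L^\infty}+\norm{D_tw}_{L^\infty}\preceq\nu^{-1}\lambda^{-2}\eps^{1/25}\le\nu^{-1}\eps^{46/25}\preceq\eps^{21/25}.
\end{equation}

\subsection{The low frequency force}

Again fix $\omega$. The contribution of this pulse to $F_{\rm low}$ is
\[
\sum_{\xi,\eta}(\xi^\perp\cdot\eta)\big(|\xi|^{-1}-|\eta|^{-1}\big)\hat Z(\xi)\overline{\hat Z(\eta)}\,e^{i(\xi-\eta)\cdot x}.
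\]
Summing over repeated indices, we have
\[
(\xi^\perp\cdot\eta)\big(|\xi|^{-1}-|\eta|^{-1}\big)=s^{ij}(\xi,\eta)\,(\xi-\eta)_i(\xi-\eta)_j,\qquad
s^{ij}(\xi,\eta)=\frac{\xi^\perp_i(\xi+\eta)_j}{|\xi||\eta|(|\xi|+|\eta|)} .
\]
So the contribution equals $-\p_i\p_jQ^{ij}$, where $Q^{ij}=\sum s^{ij}(\xi,\eta)\hat Z(\xi)\overline{\hat Z(\eta)}e^{i(\xi-\eta)\cdot x}$. The symbol $s^{ij}$ is homogeneous of degree $-1$, and $s^{ij}(\omega,\omega)=\omega_i^\perp\omega_j/|\omega|^3$.

Let $K^{ij}$ be the Schwartz function on $\RR^2\times\RR^2$ determined by
\[
\iint K^{ij}(y,y')e^{-i\xi\cdot y+i\eta\cdot y'}\,dy\,dy'=s^{ij}(\xi,\eta)\varphi(\xi-\omega)\varphi(\eta-\omega).
\]
Make the substitution of Lemma~\ref{lem:conv} in both variables, and write $Y'=Y(\alpha,t,y')$. The fast phases $e^{\pm i\lambda\omega\cdot\alpha}$ cancel, and we find
\[
Q^{ij}\circ X=\frac{\zeta^2}{\lambda}\iint K^{ij}(Y,Y')\,e^{-i\omega\cdot(y-y')}\,a(\alpha-y/\lambda)\,a(\alpha-y'/\lambda)\,dy\,dy' .
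\]
By \eqref{eq:Y},
\[
\norm{K^{ij}(Y,Y')-K^{ij}(y,y')}_{C^2_\alpha}\le\tau N^C(1+|y|+|y'|)^{-5}.
\]
Also $\norm{a(\cdot-y/\lambda)-a}_{H^2}\le\lambda^{-1}|y|\norm{a}_{H^3}$. We use these two bounds to replace $(Y,Y')$ by $(y,y')$ and to remove the translations. What remains is $\lambda^{-1}\zeta^2a^2s^{ij}(\omega,\omega)$. Since $H^2(\TT^2)$ is an algebra, \eqref{eq:a} gives
\[
\Big\|Q^{ij}\circ X-\zeta^2\,\frac{\omega_i^\perp\omega_j}{|\omega|^2}\,(C_1\eps+R_\omega)\Big\|_{H^2}\le\zeta^2\eps N^C\big(\tau+L/\lambda\big).
\]
By \eqref{eq:flow}, $\norm{\nabla^2(G\circ\Phi)-(\nabla^2G)\circ\Phi}_{L^2}\le\tau N^C\norm{G}_{H^2}$ for any function $G$. The constant $C_1\eps$ disappears upon differentiation. We arrive at
\begin{equation}\label{eq:low}
F_{\rm low}=-\sum_\omega\zeta_\omega^2\,(\PP_\omega R_\omega)\circ\Phi+E,\qquad
\norm{E}_{L^1_tL^2_x}\le\eps N^C\big(\tau+L/\lambda\big).
\end{equation}

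In particular $\norm{F_{\rm low}}_{L^1_tL^2_x}\lesssim\eps$, because $L/\lambda\preceq\eps^{2/5}$. Bernstein's inequality then gives $\norm{F_{\rm low}}_{L^1_tL^\infty_x}\lesssim\lambda\eps\lesssim\eps^{1/10}$. Together with \eqref{eq:high}, this shows that the cost of $W$ is at most $\eps^{1/30}$ when $\sigma$ is small.

\subsection{The new deviation}

On $J$ define
\[
z=\sum_\omega\Big(1-\int_{t_1}^t\zeta_\omega^2\,dt'\Big)(\PP_\omega R_\omega)\circ\Phi .
\]
Then $z(t_1)=e(t_1)$ and $z(t_1+\tau)=0$. By \eqref{eq:low}, $D_tz=F_{\rm low}-E$. By \eqref{eq:e1} and Ladyzhenskaya's inequality,
\begin{equation}\label{eq:z}
\norm{z}_{L^2}\lesssim\eps,\qquad\norm{\nabla z}_{L^2}\lesssim\eps L,\qquad\norm{z}_{L^4}^2+\norm{u[z]}_{L^4}^2\lesssim\eps^2L .
\end{equation}
Write $\theta=\theta_*+z+w+d$. Then $d$ has zero mean, $d(t_1)=0$ and $d(t_1+\tau)=e(t_1+\tau)$. Using $-\nu\Delta w=F_{\rm high}$ and $u[\theta_*]=u[\vartheta]+u[r]$, we obtain
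\begin{equation}\label{eq:d}
\p_td+u[\theta]\cdot\nabla d+u[d]\cdot\nabla(\theta_*+z+w)-\nu\Delta d=G_0+\div(G_1+G_2),
\end{equation}
where
\begin{align*}
G_0&=E-g-u[z]\cdot\nabla\theta_*,\\
G_1&=\nu\nabla z-z\,u[r+z],\\
G_2&=-w\,u[r+z+w]-z\,u[w]-\nabla\Delta^{-1}\big(D_tw+u[w]\cdot\nabla\theta_*\big).
\end{align*}

\emph{The growth rate.} We pair \eqref{eq:d} with $d$. Ladyzhenskaya's inequality for the $z$ term, and an integration by parts for the $w$ term, give
\[
\Big|\int d\;u[d]\cdot\nabla(\theta_*+z+w)\,dx\Big|\le N^2\norm{d}_{L^2}^2+C\big(\norm{\nabla z}_{L^2}+\norm{w}_{L^\infty}\big)\norm{d}_{L^2}\norm{\nabla d}_{L^2}.
\]
We absorb $\norm{\nabla d}_{L^2}$ into the dissipation. The resulting Gr\"onwall exponent on $J$ is bounded by a constant times
\[
\tau N^2+\tau\nu^{-1}\eps^2L^2+\tau\nu^{-1}\norm{w}_{L^\infty}^2 .
\]
The middle term equals $(\eps/\nu)^2\tau/T\le N^{2-M}$. The last term is $\preceq\eps^{17/25}$ by \eqref{eq:w}. So the exponent is bounded, and
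\begin{equation}\label{eq:dbound}
\norm{d(t_1+\tau)}_{L^2}\lesssim\norm{G_0}_{L^1_tL^2_x}+(\tau/\nu)^{1/2}\norm{G_1}_{L^\infty_tL^2_x}+\nu^{-1/2}\norm{G_2}_{L^\infty_tL^2_x}.
\end{equation}

\emph{The sources.} By \eqref{eq:low} and \eqref{eq:z},
\[
\norm{G_0}_{L^1_tL^2_x}\le\eps N^{C-2M}+N^{C(M)}\eps^{7/5}+\eps N^{-2}.
\]
By \eqref{eq:z} and $\eps\le N\nu$, we have $\norm{G_1}_{L^2}\lesssim\nu\eps L+\nu\eps+\eps^2L\lesssim N\nu\eps L$. Hence
\[
(\tau/\nu)^{1/2}\norm{G_1}_{L^2}\lesssim N\eps(\tau/T)^{1/2}=\eps N^{1-M/2}.
\]
The function $D_tw+u[w]\cdot\nabla\theta_*$ has frequencies of size at least $\lambda/4$. So \eqref{eq:w} gives
\[
\norm{G_2}_{L^2}\preceq\big(\nu+\eps+\eps^{21/25}+\lambda^{-1}\big)\,\nu^{-1}\eps^{46/25}\preceq\eps^{42/25},
\qquad\nu^{-1/2}\norm{G_2}_{L^2}\preceq\eps^{59/50}.
\]

We insert these bounds into \eqref{eq:dbound}, and we take $M$ large and then $\sigma$ small. This yields $\norm{e(t_1+\tau)}_{L^2}\lesssim\eps N^{-2}$. After the time $t_1+\tau$ we have $W=0$, and \eqref{eq:stab} gives $\norm{e(t_0+2T)}_{L^2}\lesssim\eps N^{-2}$. For $N$ large this is at most $\eps/N$, which proves Lemma~\ref{lem:step}. \qed

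\section{Iteration of the control step}\label{sec:iterate}

We now prove Proposition~\ref{prop:steer}. Fix $\sigma$ as in Lemma~\ref{lem:step}, so small that $(M+2)\sigma\le1/60$. Put $\kappa=\sigma/(1+\sigma)$ and $\eps=N\nu=\nu^{1-\kappa}$. Then $N=\eps^{-\sigma}$, as in the lemma, and $\eps$ is small when $\nu_*$ is small. We first keep the deviation small, and then we drive it towards zero.

\subsection{Following the inviscid solution}

We apply Lemma~\ref{lem:step} on consecutive intervals of length $2N^{-M}$, starting from $t=0$, with $\theta_*=\vartheta$. Then $r=0$ and $g=-\nu\Delta\vartheta$. On each interval
\[
\norm{g}_{L^1_tL^2_x}\le4\pi N^{-M}\nu N^3\le\eps N^{-2}.
\]
Each step ends with a deviation of at most $\eps/N=\nu$, so the next step can begin. We stop at the first endpoint $t'$ with $t'\ge S-2N^{-4}$. At least one and at most $N^{M+1}$ steps have been made, and $N^{-4}\le S-t'\le2N^{-4}$.

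\subsection{Removing the deviation}

On $[t',S]$ we have $\vartheta=\cos(\xi\cdot x)$ with $|\xi|\le N$. We now compare with the exact viscous solution
\[
\theta_*=e^{\nu|\xi|^2(S-t)}\cos(\xi\cdot x),
\]
which equals $\vartheta$ at time $S$. It is $N$-regular, since $\nu N^2\le1$. We have $g=0$ and $\norm{u[r]}_{L^\infty}\le4\nu N^{-2}\le\nu$. Also $\norm{\theta(t')-\theta_*(t')}_{L^2}\le2\nu\le\eps$.

Set $\eps_1=\eps$, $\eps_{i+1}=\eps_i^{1+\sigma}$ and $N_i=\eps_i^{-\sigma}$. Then $N_i\ge N$ and $\eps_i/N_i\le\nu$. So we may apply Lemma~\ref{lem:step} successively with $\eps_1,\eps_2,\dots$, and the $i$th step reduces the deviation from $\eps_i$ to $\eps_{i+1}$. For $\eps$ small, the total time required is
\[
\sum_i2N_i^{-M}\le4N^{-M}\le N^{-4},
\]
and the total cost is at most $\sum_i\eps_i^{1/30}\le2\eps^{1/30}$. We stop after finitely many steps, as soon as the deviation is below $\eta/2$, and we take $W=0$ afterwards. By \eqref{eq:stab}, the deviation at time $S$ is at most $\eta$.

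The perturbations have disjoint supports in time, so their costs add. Their sum $W$ is smooth and compactly supported in $(0,S)$. Its cost is at most
\[
(N^{M+1}+2)\,\eps^{1/30}\le\eps^{1/60}\le\nu^{1/100}.
\]
This completes the proof of Proposition~\ref{prop:steer}. \qed

\appendix

\section{Appendix}\label{sec:app}

We prove Proposition~\ref{prop:rigid}. In both cases \eqref{eq:energy} bounds $\theta^\nu$ in $L^\infty_tL^2_x$.

\subsection{Regularity above $1/3$}

We may assume that $\beta<1$. Let a subscript $\ell$ denote convolution with a standard even mollifier at scale $\ell$. The Riesz transforms are bounded on $B^\beta_{3,\infty}$. So the commutator estimate of \cite{CET} gives
\[
\int_0^T\!\!\int\big|\big((u^\nu\theta^\nu)_\ell-u^\nu_\ell\theta^\nu_\ell\big)\cdot\nabla\theta^\nu_\ell\big|\,dx\,dt\le C\ell^{3\beta-1}.
\]
Subtract the energy balance of $\theta^\nu_\ell$ from \eqref{eq:energy}, and use $\norm{\theta^\nu_\ell(t)}_{L^2}\le\norm{\theta^\nu(t)}_{L^2}$. We obtain
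\[
\nu\int_0^T\|\Lambda^{\gamma/2}\theta^\nu\|_{L^2}^2\,dt\le\frac12\big(\norm{\theta_0}_{L^2}^2-\norm{(\theta_0)_\ell}_{L^2}^2\big)+C\nu\ell^{-2}+C\ell^{3\beta-1}+C\norm{f^\nu-(f^\nu_\ell)_\ell}_{L^1_tL^2_x}.
\]
Letting $\nu\to0$ and then $\ell\to0$ proves (a).

\subsection{The Biot--Savart law}

By the equation, each $\theta^\nu$ extends weakly continuously to $t=T$. Every sequence $\nu\to0$ has a subsequence along which $\theta^\nu\to\theta$ weakly in $L^2$, uniformly in time. The velocities then converge strongly in $C_tL^2_x$. So $\theta$ solves the forced transport equation with a divergence free velocity in $L^\infty_tH^1_x$. By \cite{DL} it is renormalized, and therefore
\[
\frac12\norm{\theta(T)}_{L^2}^2=\frac12\norm{\theta_0}_{L^2}^2+\int_0^T\!\!\int f\theta\,dx\,dt .
\]
The work of $f^\nu$ converges to the work of $f$, and $\liminf\norm{\theta^\nu(T)}_{L^2}\ge\norm{\theta(T)}_{L^2}$. By \eqref{eq:energy}, the dissipation tends to zero. This proves (b). \qed

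\begin{thebibliography}{99}
\small

\bibitem{AS} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.} 7 (2005).

\bibitem{AV} S.~Armstrong and V.~Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE} 11 (2025).

\bibitem{Blumen} W.~Blumen. Uniform potential vorticity flow. Part I. \emph{J. Atmos. Sci.} 35 (1978).

\bibitem{BCCDS} E.~Bru\`e, M.~Colombo, G.~Crippa, C.~De~Lellis, and M.~Sorella. Onsager critical solutions of the forced Navier--Stokes equations. \emph{Commun. Pure Appl. Anal.} 23 (2024).

\bibitem{BDL} E.~Bru\`e and C.~De~Lellis. Anomalous dissipation for the forced 3D Navier--Stokes equations. \emph{Comm. Math. Phys.} 400 (2023).

\bibitem{BJN} E.~Bru\`e, R.~Jin, and Q.-H.~Nguyen. Flexibility for the SQG equation with an $L^{4/3+}$ active scalar. arXiv:2608.16641.

\bibitem{BSV} T.~Buckmaster, S.~Shkoller, and V.~Vicol. Nonuniqueness of weak solutions to the SQG equation. \emph{Comm. Pure Appl. Math.} 72 (2019).

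\bibitem{CKL} X.~Cheng, H.~Kwon, and D.~Li. Non-uniqueness of steady-state weak solutions to the surface quasi-geostrophic equations. \emph{Comm. Math. Phys.} 388 (2021).

\bibitem{CP} A.~Cheskidov and Q.~Peng. Anomalous dissipation at Onsager-critical regularity. arXiv:2512.24568.

\bibitem{CET} P.~Constantin, W.~E, and E.~S.~Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165 (1994).

\bibitem{CMT} P.~Constantin, A.~Majda, and E.~Tabak. Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar. \emph{Nonlinearity} 7 (1994).

\bibitem{CTV} P.~Constantin, A.~Tarfulea, and V.~Vicol. Absence of anomalous dissipation of energy in forced two dimensional fluid equations. \emph{Arch. Ration. Mech. Anal.} 212 (2014).

\bibitem{CW} P.~Constantin and J.~Wu. Behavior of solutions of 2D quasi-geostrophic equations. \emph{SIAM J. Math. Anal.} 30 (1999).

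\bibitem{CMZ} D.~C\'ordoba and L.~Mart\'inez-Zoroa. Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force. Preprint, 2023.

\bibitem{DGR} M.~Dai, V.~Giri, and R.-O.~Radu. An Onsager-type theorem for SQG. Preprint, 2024.

\bibitem{DRLP} L.~De~Rosa, M.~Latocca, and J.~Park. Global existence, Hamiltonian conservation and vanishing viscosity for the surface quasi-geostrophic equation. Preprint, 2025.

\bibitem{DRY} L.~De~Rosa and U.~K.~Yuzbasioglu. Hamiltonian compactness and dissipation for the generalized SQG equation in the inviscid limit. arXiv:2604.19732.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).

\bibitem{DEIJ} T.~Drivas, T.~Elgindi, G.~Iyer, and I.-J.~Jeong. Anomalous dissipation in passive scalar transport. \emph{Arch. Ration. Mech. Anal.} 243 (2022).

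\bibitem{HPGS} I.~Held, R.~Pierrehumbert, S.~Garner, and K.~Swanson. Surface quasi-geostrophic dynamics. \emph{J. Fluid Mech.} 282 (1995).

\bibitem{IM} P.~Isett and A.~Ma. A direct approach to nonuniqueness and failure of compactness for the SQG equation. \emph{Nonlinearity} 34 (2021).

\bibitem{IV} P.~Isett and V.~Vicol. H\"older continuous solutions of active scalar equations. \emph{Ann. PDE} 1 (2015).

\bibitem{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem{LLW} R.~Liu, K.~Lu, and Z.~Wang. Mixed third-order flux laws for dual cascade in the stochastic SQG equation. arXiv:2606.26788.

\bibitem{LI} S.-Z.~Looi and P.~Isett. A proof of Onsager's conjecture for the SQG equation. Preprint, 2024.

\bibitem{VTB} N.~Valade, S.~Thalabard, and J.~Bec. Anomalous dissipation and spontaneous stochasticity in deterministic surface quasi-geostrophic flow. \emph{Ann. Henri Poincar\'e} 25 (2024).

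\end{thebibliography}

\end{document}
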